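\documentclass[10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\Mah}{\mathsf M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}

\title{The Odlyzko--Poonen conjecture at every density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Take a monic polynomial of degree $n$ with constant coefficient $1$ whose other coefficients are independently $1$ with probability $\beta$ and $0$ otherwise. For $\beta=1/2$, Kogler proved that it is irreducible with high probability. We show that this holds as soon as $V=n\beta(1-\beta)$ tends to infinity, however slowly. The probability of reducibility is $(2\pi V)^{-1/2}+O(V^{-1})$, uniformly in $n$ and $\beta$. We also treat a prescribed number of terms, as well as arbitrary bounded coefficient laws that vary with the degree.
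\end{abstract}
\maketitle

\section{Introduction}
For $n\ge3$ and $0<\beta<1$, let
\[
P_{n,\beta}=1+\sum_{j=1}^{n-1}a_jx^j+x^n,
\]
where the $a_j\in\{0,1\}$ are independent and $\Prob(a_j=1)=\beta$. The conjecture of Odlyzko and Poonen \cite{OP93} asserts that $P_{n,1/2}$ is irreducible over $\Q$ with probability $1-o(1)$. After work of Konyagin \cite{Kon99}, it was proved under the Generalized Riemann Hypothesis by Breuillard and Varj\'u \cite{BV19}, whose result covers general coefficient laws. Bary-Soroker, Koukoulopoulos and Kozma \cite{BSKK23} dealt unconditionally with laws that are sufficiently spread out. Recently Kogler \cite{Kog26} proved the conjecture, showing that $P_{n,1/2}$ is reducible with probability $\sqrt{2/(\pi n)}+O(n^{-1})$. His proof uses that $P_{n,1/2}$ is uniformly distributed modulo $2$.

At the opposite extreme are polynomials with a fixed number of terms. Filaseta and Kalogirou \cite{FK25}, following Schinzel, showed that their noncyclotomic part is almost always irreducible. Kalogirou \cite{Kal24} obtained irreducibility with probability tending to one when first the degree and then the number of terms tends to infinity.

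We treat the entire range of densities at once.

\begin{theorem}\label{thm:main}
Let $V=n\beta(1-\beta)$. Uniformly in $n\ge3$ and $0<\beta<1$,
\begin{equation}\label{eq:main}
\Prob(P_{n,\beta}\text{ is reducible over }\Q)=\frac1{\sqrt{2\pi V}}+O(V^{-1}).
\end{equation}
Moreover, for $1\le r\le n-2$, among the $\binom{n-1}r$ polynomials $1+x^{j_1}+\dots+x^{j_r}+x^n$ with $0<j_1<\dots<j_r<n$, the proportion of reducible ones is $O(\min(r,n-1-r)^{-1/2})$. Both implied constants are absolute.
\end{theorem}

The case $\beta=1/2$ of \eqref{eq:main} is \cite[Theorem 1.1]{Kog26}. The condition $V\to\infty$ cannot be weakened. Indeed, if $n$ is odd, then with probability at least $e^{-2V}$ we have $a_{2i-1}=a_{2i}$ for all $i$, and in that case $x+1$ is a factor. So along odd $n$, the polynomial $P_{n,\beta(n)}$ is irreducible with probability tending to one \emph{if and only if} $V\to\infty$.

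Our method is not restricted to the coefficients $0$ and $1$. Let $H\ge1$, let $\mu$ be any probability measure on $\Z\cap[-H,H]$, and fix nonzero integers $a_0,a_n\in[-H,H]$. Throughout the paper,
\[
P=\sum_{j=0}^na_jx^j,\qquad p=1-\max_a\mu(a),\qquad k=np,
\]
where $a_1,\dots,a_{n-1}$ are independent with law $\mu$. Thus about $k$ coefficients differ from the most likely value. We refer to $P=P_{n,\beta}$, with $H=1$, as the \emph{binary case}; there $V\le k\le2V$. The Kolmogorov--Rogozin inequality gives $\Prob(P(\pm1)=0)\ll k^{-1/2}$. We show that the same bound holds for the probability of any factorization.

\begin{theorem}\label{thm:general}
There is an absolute constant $c_0>0$ such that, whenever $H\le k^{c_0}$,
\[
\Prob(P\text{ is reducible over }\Q)=\Prob\bigl(P(1)P(-1)=0\bigr)+O(k^{-1})=O(k^{-1/2}).
\]
The implied constants are absolute.
\end{theorem}

This includes every fixed non-degenerate law of finite support, but the point of the theorem is that $\mu$ may depend on $n$ and that $n$ may be arbitrarily large in terms of $k$. As in \cite{BV19} and \cite{Kog26}, the error is much smaller once cyclotomic factors are set aside.

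\begin{theorem}[The noncyclotomic part]\label{thm:noncyc}
Suppose that $H\le k^{c_0}$. With probability $1-O(\exp(-k^{1/20}))$ we have $P=\Phi I$, where $\Phi$ is a product of cyclotomic polynomials and $I$ is irreducible over $\Q$ and vanishes at no root of unity. In the binary case the probability is also $1-O(\exp(-k/(\log n)^C))$, for an absolute constant $C$.
\end{theorem}

The last bound is optimal up to the power of the logarithm, since $P_{n,\beta}$ equals $1+x^n$ or $1+x+\dots+x^n$ with probability at least $e^{-2k}$.

We now outline the proof. Write $F^*(x)=x^{\deg F}F(1/x)$. If $P=AB$ in $\Z[x]$, we call $Q=AB^*$ a \emph{twin} of $P$. It has degree $n$ and satisfies $Q(0)\ne0$ and $QQ^*=PP^*$. The twin is \emph{non-trivial} if $A^*\ne\pm A$ and $B^*\ne\pm B$. This device goes back to Ljunggren \cite{Lju60}; see also Filaseta \cite{Fil99}. We follow the plan of \cite{FK25} and \cite{Kog26}, which is to show that non-trivial twins are rare and to deal with reciprocal factors separately. The main work is in the following result.

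\begin{theorem}\label{thm:twin}
Suppose that $H\le k^{c_0}$. The probability that $P$ has a non-trivial twin is $O(\exp(-k^{1/20}))$. In the binary case it is $O(\exp(-k/(\log 3k)^C))$, for an absolute constant $C$.
\end{theorem}

In place of reduction modulo $2$ we use the complex roots of $P$. Fix all coefficients outside a short window in the middle. We show that only very few possibilities remain for the first $0.495n$ coefficients of a twin $Q$. A short initial segment of $Q$, which we count using a subharmonic function, decides which of the well separated roots of $P$ in the unit disc belong to $Q$ and which belong to $Q^*$. After division by the corresponding Blaschke product, nearly all later coefficients can be recovered by rounding to the nearest integer. An algebraic argument then shows that each of the few possibilities is very unlikely. The number of possibilities and their probabilities are both powers of $n$ with exponents depending only on $k$. This is why $k$ may grow arbitrarily slowly.

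We do not know whether Theorem~\ref{thm:general} holds with no restriction on $H$, and we do not expect the exponent $1/20$ to be optimal.

\subsection*{Notation} The letters $c,C$ denote positive absolute constants that may change from line to line. Implied constants are absolute unless stated otherwise. We write $[f]_j$ for the coefficient of $x^j$ in $f$, $\ord f$ for the order of vanishing at $0$, $\|f\|_1$ and $\|f\|_2$ for the norms of the coefficient vector, and $\Mah(f)$ for the Mahler measure. Recall that $\Mah(f)\le\|f\|_1$. All the theorems are trivial for bounded $k$, so we assume that $k$, and hence $n\ge k$, is sufficiently large. We fix $b$ with $\mu(b)=1-p$ and call an index $1\le j\le n-1$ \emph{marked} if $a_j\ne b$.

\section{Proof of Theorem~\ref{thm:twin}}

Let $c_1>0$ be the absolute constant defined in Section~\ref{sec:typical}; it depends only on a fixed Gaussian measure. Put $D=\max(5,4/c_1)$ and $c_0=1/(200D)$, and set
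\[
\Lambda=(H\log k)^D,\qquad
N=\begin{cases}k/\Lambda^2&\text{in the binary case,}\\ k^{1/10}&\text{otherwise,}\end{cases}
\qquad j_0=\lceil N/p\rceil,\qquad K=20H^2k.
\]
Since $k$ is large,
\begin{equation}\label{eq:parameters}
\Lambda\le k^{1/100},\qquad k^{1/10}\le N\le k/\Lambda^2,\qquad j_0\le 2n/\Lambda^2,\qquad K\le k^2,\qquad e^{-\Lambda}\le K^{-7}.
\end{equation}
We shall bound the probability in Theorem~\ref{thm:twin} by $O(\exp(-N/\Lambda^3))$, which gives both assertions. Let
\[
J=\lceil0.499n\rceil,\qquad L=\lceil0.495n\rceil,\qquad w=n-2L\le n/100,\qquad W=\{J,\dots,n-J\}.
\]
The \emph{outer coefficients} are the $a_j$ with $j\notin W$. They determine $P$ and $P^*$ modulo $x^J$. For $0<|\alpha|<1$ write $\ell(\alpha)=-\log|\alpha|$. We call a possible value of $P$ \emph{typical} if it has the following three properties.
\begin{itemize}
\item[(T1)] At most $2k$ indices are marked. At least $k/1000$ of them lie in $W$, and at most $2\Lambda N$ lie in each of $[0,\Lambda j_0]$ and $[n-\Lambda j_0,n]$.
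\item[(T2)] If $f_0,f_1,f_2\in\Q[x]$ have degree at most $4w$ and $f_0P^2+f_1PP^*+f_2(P^*)^2\equiv0\pmod{x^L}$, then $f_0=f_1=f_2=0$.
\item[(T3)] Let $R=(1-x)^2PP^*$. There is a set $Z$ of roots of $P$ such that $\sum_{\alpha\in Z}\ell(\alpha)\ge c_1\log\Lambda$ and, for each $\alpha\in Z$,
\[
\Lambda/j_0\le\ell(\alpha)\le1\qquad\text{and}\qquad|R'(\alpha)|\ge1/\ell(\alpha).
\]
\end{itemize}

Theorem~\ref{thm:twin} follows from three propositions, of which the second is the core of the paper.

\begin{proposition}\label{prop:typical}
The polynomial $P$ is typical with probability $1-O(\exp(-N/\Lambda^3))$.
\end{proposition}

\begin{proposition}\label{prop:few}
The twins of all typical polynomials with given outer coefficients lie in at most $n^{k/(\log k)^3}$ residue classes modulo $x^L$.
\end{proposition}

\begin{proposition}\label{prop:class}
Fix the outer coefficients and a residue class modulo $x^L$. The conditional probability that $P$ is typical and has a non-trivial twin in this class is at most $n^{-ck/(\log k)^2}$.
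\end{proposition}

\subsection{Typical polynomials}\label{sec:typical}

\begin{proof}[Proof of Proposition~\ref{prop:typical}]
By Chernoff's bound, (T1) fails with probability $O(e^{-c\Lambda N})$.

\emph{Property \textup{(T2)}.} Suppose that $P_1$ and $P_2$ both violate (T2), that $P_1\equiv P_2\pmod{x^L}$, and that $P_1^*\equiv P_2^*\pmod{x^{16w+1}}$. Put $y_i=P_i^*/P_i$. There is a nonzero $F_i\in\Q[x][Y]$, of degree at most $4w$ in $x$ and at most $2$ in $Y$, with $\ord F_i(y_i)\ge L$. Factor $F_i$ over the field of Puiseux series. Its leading coefficient has order at most $4w$, so it has a root $\xi_i$ with
\[
\ord(y_i-\xi_i)\ge(L-4w)/2\ge0.22n>16w .
\]
Hence $\ord(\xi_1-\xi_2)>16w$. Each $\xi_i$ is either constant or satisfies $[\CC(x,\xi_1,\xi_2):\CC(\xi_i)]\le2\cdot4w$. So $\xi_1-\xi_2$ has at most $16w$ poles, with multiplicity, on the curve with function field $\CC(x,\xi_1,\xi_2)$. As it has a zero of larger multiplicity, $\xi_1=\xi_2$. Therefore $P_1^*$ and $P_2^*$ agree in all degrees below $0.22n$.

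Thus, given all other coefficients, at most one choice of the $a_{n-j}$ with $0.16n<j<0.22n$ violates (T2). So (T2) fails with probability at most $(1-p)^{n/20}\le e^{-k/20}$.

\emph{Property \textup{(T3)}.} We use a central limit theorem to find a root in a given small disc with probability bounded below, and then apply concentration of measure. Let $\sigma^2$ be the variance of $\mu$. Two independent samples from $\mu$ differ with probability at least $p$, so $\sigma^2\ge p/2$. Consider the scales $t=2^m\Lambda/j_0$, for integers $0\le m\le\log_2\Lambda$. They satisfy $p/t\ge N/\Lambda^2$, and as $k\to\infty$ we have, uniformly,
\begin{equation}\label{eq:scales}
t\to0,\qquad tn\to\infty,\qquad H\sqrt t/\sigma\to0.
\end{equation}
Let $\Omega=\{\zeta:|\zeta-2|<1\}$, and let $\cH$ be the Hilbert space of pairs of holomorphic functions on $\Omega$ that are square integrable with respect to area. For $\theta\in[\pi/3,2\pi/3]$ define $X_{t,\theta}\in\cH$ by
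\[
X_{t,\theta}(\zeta)=\frac{\sqrt t}\sigma\Bigl(P(e^{i\theta-t\zeta}),\,P^*(e^{i\theta-t\zeta})\Bigr).
\]
We claim that, along any sequence of parameters with $k\to\infty$, the law of $X_{t,\theta}$ converges to one and the same centered Gaussian measure $\Gamma$ on $\cH$.

For $|\zeta-2|\le3/2$, the point $z=e^{i\theta-t\zeta}$ satisfies $|z|\le e^{-t/2}$ and $|1-z|\ge1/2$. So $P(z)$ and $P^*(z)$ have mean $O(H)$ and variance at most $\sigma^2/t$. Thus $\E|X_{t,\theta}(\zeta)|^2\ll1$ on this larger disc, and the laws are tight by Montel's theorem. Next fix $\psi=(\psi_1,\psi_2)\in\cH$, and for $m=1,2$ put $g_m(s)=\int_\Omega e^{-s\zeta}\overline{\psi_m(\zeta)}$. Then $|g_m(s)|+|g_m'(s)|\ll_\psi e^{-s}$ for $s\ge0$, and
\[
\re\langle X_{t,\theta},\psi\rangle=\frac{\sqrt t}\sigma\sum_{j=0}^na_j\re\Bigl(e^{ij\theta}g_1(tj)+e^{i(n-j)\theta}g_2(t(n-j))\Bigr).
\]
Both $e^{i\theta}$ and $e^{2i\theta}$ are bounded away from $1$, so the sums $\sum_je^{ij\theta}g_m(tj)$ and $\sum_je^{2ij\theta}g_m(tj)^2$ are $O_\psi(1)$ by partial summation. By \eqref{eq:scales}, the summands above tend to zero uniformly, the mean tends to zero, and the variance tends to
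\begin{equation}\label{eq:variance}
\frac12\int_0^\infty\bigl(|g_1(s)|^2+|g_2(s)|^2\bigr)\,ds;
\end{equation}
the cross terms between $g_1$ and $g_2$ contribute $O_\psi(tne^{-tn})$. The claim follows from Lindeberg's theorem.

If \eqref{eq:variance} vanishes, then $g_1=g_2=0$. Differentiating at $s=0$ shows that $\psi_1$ and $\psi_2$ are orthogonal to all polynomials, so $\psi=0$. A centered Gaussian measure on a separable Hilbert space has full support if every nonzero continuous real linear functional has positive variance \cite[Section 3.6]{Bog98}. Hence $\Gamma$ has full support.

Let $X_0=(\zeta-2,1)$. By Cauchy's estimates and Rouch\'e's theorem there is an absolute $\eps>0$ with the following property. If $\|(f_1,f_2)-X_0\|<2\eps$, then $f_1$ has a zero $\zeta_0$ with $|\zeta_0-2|<1/2$ and $|f_1'(\zeta_0)|,|f_2(\zeta_0)|\ge1/2$. Define
\[
\gamma=\tfrac12\Gamma\{X:\|X-X_0\|<\eps\}>0,\qquad c_1=\gamma/6.
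\]
For large $k$, the claim gives $\Prob(\|X_{t,\theta}-X_0\|<\eps)\ge\gamma$ for all our $t$ and $\theta$.

Fix a scale $t$ and let $\Theta=2t\Z\cap[\pi/3,2\pi/3]$, so that $|\Theta|\ge1/(2t)$. Let $E$ be the set of values of $P$ for which $\|X_{t,\theta}-X_0\|<\eps$ for at least $\gamma|\Theta|/2$ angles $\theta\in\Theta$. Then $\Prob(E)\ge\gamma/2$. Put
\[
\omega_j=e^{-2tj}+e^{-2t(n-j)},\qquad d(P)=\min_{\tilde P\in E}\ \sum_{j:\,a_j\ne\tilde a_j}\omega_j .
\]
The discs $i\theta-t\Omega$ with $\theta\in\Theta$ are disjoint and lie in the rectangle $(-3t,-t)+i(0,2\pi)$. So Parseval's identity gives, for any two values $P$ and $\tilde P$,
\[
\sum_{\theta\in\Theta}\|X_{t,\theta}-\tilde X_{t,\theta}\|^2\le\frac{4\pi}{\sigma^2}\sum_j\omega_j|a_j-\tilde a_j|^2\le\frac{16\pi H^2}{\sigma^2}\sum_{j:\,a_j\ne\tilde a_j}\omega_j .
\]
Call $\theta\in\Theta$ \emph{good} if $\|X_{t,\theta}-X_0\|<2\eps$. If fewer than $\gamma|\Theta|/4$ angles are good, then the left side is at least $\eps^2\gamma|\Theta|/4$ for every $\tilde P\in E$. In that case $d(P)\ge2r$, where $r=cp/(H^2t)$ for a small absolute constant $c$.

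Changing $a_j$ changes $d(P)$ by at most $\omega_j\le2$, and $a_j=b$ with probability $1-p$. So the $j$th increment of the Doob martingale of $d(P)$ is bounded by $2$ and has conditional variance at most $p\omega_j^2$. Freedman's inequality \cite{Fre75} gives
\[
\Prob\bigl(|d(P)-\E d(P)|\ge r\bigr)\le2\exp\Bigl(-\frac{r^2}{2p\sum_j\omega_j^2+4r}\Bigr)\le2\exp\Bigl(-\frac{cN}{H^4\Lambda^2}\Bigr).
\]
The right side is less than $\gamma/2$ and $d$ vanishes on $E$, so $\E d(P)<r$. Hence the same bound holds for $\Prob(d(P)\ge2r)$. Summing over the scales, we find that with probability $1-O(\exp(-N/\Lambda^3))$ there are at least $\gamma/(8t)$ good angles at every scale $t$.

A good angle gives a root $\alpha=e^{i\theta-t\zeta_0}$ of $P$ with $3t/2<\ell(\alpha)<5t/2$ and
\[
|R'(\alpha)|=|1-\alpha|^2|P'(\alpha)P^*(\alpha)|\ge\frac{\sigma^2}{16t^2}\ge\frac1{\ell(\alpha)} .
\]
Different pairs $(t,\theta)$ give different roots. Each scale contributes at least $3\gamma/16\ge c_1$ to $\sum\ell(\alpha)$, and there are at least $\log\Lambda$ scales. This proves (T3).
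\end{proof}

\subsection{Counting twins}
We use two lemmas. The first turns integrality into a counting bound.

\begin{lemma}\label{lem:round}
Let $m\le n$ and $\mathcal S\subset\R^m$. Suppose that any two distinct elements of $\mathcal S$ differ by at least $1$ in some coordinate. Suppose also that each $y\in\mathcal S$ can be written as $y'+y''$ with $\|y'\|_2^2\le s$ and $\|y''\|_\infty\le1/4$. Then $|\mathcal S|\le n^{32s}$.
\end{lemma}

\begin{proof}
The map $y\mapsto z$, with $z_j=\lfloor y_j+1/2\rfloor$, is injective on $\mathcal S$. If $z_j\ne0$, then $|y'_j|\ge1/4$, and so $|z_j|\le|y_j'|+3/4\le16|y'_j|^2$. Thus $\|z\|_1\le16s$. There are at most $(2m+1)^{16s}$ such integer vectors.
\end{proof}

The second lemma bounds a primitive of $uv'$ in terms of the product $uv$, with only a logarithmic dependence on the size of the two factors. The polynomial $uv'$ is also used to encode a factorization in the algorithm of \cite{BHKS09}. Write $\|f\|_{(\rho)}^2=\sum_j|[f]_j|^2\rho^{2j}$ for the mean of $|f|^2$ on the circle $|z|=\rho$.

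\begin{lemma}\label{lem:primitive}
Let $u,v$ be nonzero polynomials with $|u|,|v|\le K$ and $|uv|\le M$ on the disc $|z|\le\rho$, where $M\ge1$. Then $U(z)=\int_0^zuv'$ satisfies $\|U\|_{(\rho)}\le9M\log K$.
\end{lemma}

\begin{proof}
Let $\tau=1/\log K<1$, and put
\[
h=uv-u(0)v(0)-\tau U,\qquad\Psi=|u|^2|v|^{2-2\tau}.
\]
On the disc we have $\Psi=|uv|^{2-2\tau}|u|^{2\tau}\le e^2M^2$. Away from the zeros of $v$, a local branch of $uv^{1-\tau}$ has derivative $v^{-\tau}h'$. So the Laplacians satisfy
\[
\Delta\Psi=4|v|^{-2\tau}|h'|^2\ge e^{-2}\Delta|h|^2 .
\]
The function $e^2\Psi-|h|^2$ is therefore continuous and subharmonic off a finite set, hence subharmonic. It is nonnegative at $0$, so its mean on $|z|=\rho$ is nonnegative. This gives $\|h\|_{(\rho)}\le e^2M$, and so $\tau\|U\|_{(\rho)}\le(1+e^2)M\le9M$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:few}]
To each twin $Q$ of a typical $P$ with the given outer coefficients we attach the pair
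\[
u=(1-x)Q,\qquad v=(1-x)Q^*.
\]
The product $uv=(1-x)^2PP^*$ has nonzero constant term and is the same modulo $x^J$ for all pairs. So for $j\le J$, the residue modulo $x^j$ of any one of $Q,Q^*,u,v$ determines those of the other three. We call this information the \emph{class modulo $x^j$} of the pair.

By (T1), the polynomial $(1-x)P$ has at most $4k+4$ nonzero coefficients, each of size at most $2H$. On the unit circle $|Q|=|Q^*|=|P|$. As $u$ and $v$ have integer coefficients, we obtain
\begin{equation}\label{eq:norms}
\|u\|_1\le\|u\|_2^2\le K,\qquad\|v\|_1\le\|v\|_2^2\le K.
\end{equation}

\emph{Step 1: there are $n^{O(k/\Lambda)}$ classes modulo $x^{j_0}$.} Let $\rho=e^{-1/j_0}$. By (T1),
\begin{equation}\label{eq:ends}
\sum_{j=0}^n\bigl(|a_j-b|+|a_{n-j}-b|\bigr)\rho^j\ll H\Lambda N+Hke^{-\Lambda}\ll H\Lambda N.
\end{equation}

Suppose first that we are not in the binary case. By \eqref{eq:ends}, both $(1-z)P(z)$ and $(1-z)P^*(z)$ are $O(H\Lambda N)$ for $|z|\le\rho$. Lemma~\ref{lem:primitive} applies with $M\ll(H\Lambda N)^2$ and gives
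\[
\sum_{1\le j<j_0}[U]_j^2\le e^2\|U\|_{(\rho)}^2\ll(H\Lambda N)^4(\log k)^2\le k^{1/2}.
\]
For $j\ge1$ we have
\[
[U]_j=u(0)[v]_j+\frac1j\sum_{i=1}^{j-1}i\,[v]_i[u]_{j-i}.
\]
So if two pairs have the same class modulo $x^j$ but not modulo $x^{j+1}$, their values of $[U]_j$ differ by a nonzero integer. There are at most $2K$ choices of $v(0)$. For each of them, Lemma~\ref{lem:round}, applied to the vectors $([U]_j)_{1\le j<j_0}$, leaves $n^{O(\sqrt k)}$ classes. This suffices.

In the binary case, the twin $Q$ again has coefficients in $\{0,1\}$; see \cite{Fil99} or \cite[Lemma 3.1]{Kog26}. If $b=0$, then \eqref{eq:ends} gives $Q(\rho)Q^*(\rho)=P(\rho)P^*(\rho)\ll(\Lambda N)^2$. So one of $Q$ and $Q^*$ has $O(\Lambda N)$ ones among its first $j_0$ coefficients. If $b=1$, put $\Sigma=1+\rho+\dots+\rho^n$. Then
\[
Q(\rho)\ge P(\rho)P^*(\rho)/\Sigma\ge P(\rho)+P^*(\rho)-\Sigma\ge\Sigma-O(\Lambda N),
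\]
so $Q$ has $O(\Lambda N)$ zeros among its first $j_0$ coefficients. Either way there are $n^{O(\Lambda N)}=n^{O(k/\Lambda)}$ classes.

\emph{Step 2: each class modulo $x^{j_0}$ splits into at most $n^{32K\Lambda^{-c_1}}$ classes modulo $x^L$.} Fix one pair $(u_0,v_0)$ in the class, and let $Z$ be the set given by (T3) for the polynomial it comes from. Each $\alpha\in Z$ is a simple root of $u_0v_0$. The argument below is symmetric in $u$ and $v$, so we may assume that $Z_0=\{\alpha\in Z:u_0(\alpha)=0\}$ carries at least half of $\sum_{\alpha\in Z}\ell(\alpha)$. The Blaschke product
\[
\cB(z)=\prod_{\alpha\in Z_0}\frac{z-\alpha}{1-\bar\alpha z}
\]
then satisfies $|\cB(0)|^2\le\Lambda^{-c_1}$. By the maximum principle, $|u_0/\cB|\le K$ on the unit disc. Since $|u_0(0)|\ge1$, it follows that $\sum_{\alpha\in Z_0}\ell(\alpha)\le\log K$.

Let $\alpha\in Z_0$. By (T3) we have $|u_0'(\alpha)v_0(\alpha)|\ge1/\ell(\alpha)$. By \eqref{eq:norms} we have $|v_0(\alpha)|\le K$ and $|u_0'(\alpha)|\le K\max_jj|\alpha|^{j-1}\le K/\ell(\alpha)$. Hence
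\[
|v_0(\alpha)|\ge\frac1K,\qquad|\cB'(\alpha)|\ge\frac{|u_0'(\alpha)|}K\ge\frac1{K^2\ell(\alpha)}.
\]
Now let $(u,v)$ be any pair in the class. Since $v\equiv v_0\pmod{x^{j_0}}$ and $|\alpha|^{j_0}\le e^{-\Lambda}$, we get $|v(\alpha)|\ge1/K-2Ke^{-\Lambda}\ge1/(2K)$. Since $uv\equiv u_0v_0\pmod{x^J}$, we get $|u(\alpha)v(\alpha)|\le2K^2|\alpha|^J$. Thus $u$ nearly vanishes on $Z_0$:
\begin{equation}\label{eq:vanish}
|u(\alpha)|\le4K^3|\alpha|^J .
\end{equation}

Let $y_j$ be the $j$th Taylor coefficient at $0$ of $\cB(0)u/\cB$. By the residue theorem, $y_j=y'_j+y''_j$ with
\[
y'_j=\frac{\cB(0)}{2\pi i}\oint_{|z|=1}\frac{u(z)\,dz}{\cB(z)z^{j+1}},\qquad
y''_j=-\cB(0)\sum_{\alpha\in Z_0}\frac{u(\alpha)}{\cB'(\alpha)\alpha^{j+1}}.
\]
As $|\cB|=1$ on the unit circle, Bessel's inequality gives $\sum_j|y_j'|^2\le|\cB(0)|^2\|u\|_2^2\le K\Lambda^{-c_1}$. For $j<L$, we use \eqref{eq:vanish} and $J-L\ge j_0$ to obtain
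\[
|y''_j|\le4K^5\sum_{\alpha\in Z_0}\ell(\alpha)|\alpha|^{J-L}\le4K^5e^{-\Lambda}\log K\le1/4 .
\]
The power series $\cB(0)/\cB$ has constant term $1$ and is the same for all pairs in the class. So if two polynomials $u$ first differ in degree $j$, their values of $y_j$ differ by a nonzero integer. Lemma~\ref{lem:round}, applied to the vectors $(\re y_j)_{0\le j<L}$, completes Step 2.

By the choice of $D$, both $k/\Lambda$ and $K\Lambda^{-c_1}$ are $O(k/(\log k)^4)$. The proposition follows.
\end{proof}

\subsection{Twins in a fixed class}
In this subsection the outer coefficients are fixed, and $\Prob_W$ denotes the conditional probability.

\begin{lemma}\label{lem:code}
Let $\cC$ be a set of typical polynomials with the given outer coefficients. Let $T\le10\log k$, and let $W_1,\dots,W_T\subset W$ cover all but at most one element of $W$. Suppose that no difference of two distinct elements of $\cC$ is supported in a single $W_i$. Then $\Prob_W(\cC)\le n^{-ck/(\log k)^2}$.
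\end{lemma}

\begin{proof}
Let $\lambda=-\log\min(p,1/2)$. Then $\mu(a)\le e^{-\lambda}$ for all $a\ne b$, and $\log n\le\log k+\lambda\le2\lambda\log k$. By (T1), every $P\in\cC$ has at least $k/(2000T)$ marked indices in some $W_i$. Given the coefficients outside $W_i$, at most one choice of those inside gives an element of $\cC$. If this choice has at least $k/(2000T)$ marked indices, its probability is at most $e^{-\lambda k/(2000T)}$. Summing over $i$ proves the lemma.
\end{proof}

The next proof uses Lenstra's gap principle \cite{Len99}.

\begin{lemma}\label{lem:factor}
Let $G\in\Z[x]$ be irreducible with $G(0)\ne0$ and $G^*\ne\pm G$. Then
\[
\Prob_W(P\text{ is typical and }G\mid P)\le n^{-ck/(\log k)^2}.
\]
\end{lemma}

\begin{proof}
Smyth's theorem \cite{Smy71} gives $\Mah(G)\ge1.32>e^{1/4}$. Let $d=\deg G$ and $T=\lceil4\log K\rceil+2$, and put $W_i=\{j\in W:\lfloor j/d\rfloor\equiv i\pmod T\}$. The difference $\delta$ of two typical polynomials has $\|\delta\|_1\le K$. By Lemma~\ref{lem:code}, it suffices to show that such a $\delta$, if it is nonzero and supported in one $W_i$, cannot vanish at a root $\alpha$ of $G$.

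Suppose that it does. After division by a power of $x$ we have $\delta=f+x^{Td}g$, with $f\ne0$ and $\deg f<d$. Then $f(\alpha)=-\alpha^{Td}g(\alpha)$ is nonzero. At every place $\nu$ of $\Q(\alpha)$,
\[
|f(\alpha)|_\nu\le K_\nu\max(1,|\alpha|_\nu)^d\min(1,|\alpha|_\nu)^{Td},
\]
where $K_\nu=K$ if $\nu$ is archimedean and $K_\nu=1$ otherwise. Both $\alpha$ and $1/\alpha$ have logarithmic Weil height $d^{-1}\log\Mah(G)$. So the product formula gives $(T-1)\log\Mah(G)\le\log K$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:class}]
For each polynomial $P$ in the event, choose a non-trivial twin $Q=AB^*$ in the given class. Call $P$ \emph{special} if $Q/P=B^*/B$ or $Q/P^*=A/A^*$ is a quotient of two polynomials of degree at most $3w$.

We first treat the special polynomials. The power series $Q/P$ and $Q/P^*$ are prescribed modulo $x^L$. As $L>6w$, at most one quotient of polynomials of degree at most $3w$ fits each prescription. The function $B^*/B$ is nonconstant and $\deg B^*=\deg B$, so its reduced denominator has a nonconstant irreducible factor $G$. This $G$ divides $B$, and hence $P$. Also $G^*\ne\pm G$, since otherwise $G$ would divide $B$ and $B^*$ equally often. The same applies to the reduced numerator of $A/A^*$. Thus every special $P$ is divisible by one of at most two fixed polynomials $G$, and Lemma~\ref{lem:factor} gives the required bound.

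Let $\cC$ be the set of the remaining polynomials. By Lemma~\ref{lem:code} we may assume that $|\cC|\ge2$. Fix $P_0\in\cC$, with twin $Q_0=A_0B_0^*$. For any $P\in\cC$, the polynomials $P$, $P^*$, $Q$ and $Q^*=PP^*/Q$ agree modulo $x^L$ with $P_0$, $P_0^*$, $Q_0$ and $Q_0^*$. Hence
\[
P=P_0+x^L\delta,\qquad Q=Q_0+x^L\eta,\qquad\deg\delta,\deg\eta\le w.
\]
Write $\delta^\dagger=x^w\delta(1/x)$, so that $P^*=P_0^*+x^L\delta^\dagger$, and similarly for $\eta$. Subtracting $Q_0Q_0^*=P_0P_0^*$ from $QQ^*=PP^*$ gives
\begin{equation}\label{eq:linear}
\eta Q_0^*+\eta^\dagger Q_0=\delta P_0^*+\delta^\dagger P_0+x^L(\delta\delta^\dagger-\eta\eta^\dagger).
\end{equation}

We claim that $\delta_1\delta_2^\dagger=\delta_1^\dagger\delta_2$ for any two elements of $\cC$. Suppose not, and put
\[
\mathbf D=\begin{pmatrix}\delta_1&\delta_1^\dagger\\ \delta_2&\delta_2^\dagger\end{pmatrix},\qquad
\mathbf E=\begin{pmatrix}\eta_1&\eta_1^\dagger\\ \eta_2&\eta_2^\dagger\end{pmatrix},\qquad f=\det\mathbf E .
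\]
If $f=0$, there is a nonzero row vector $y$ of polynomials of degree at most $w$ with $y\mathbf E=0$. Then $(g_1,g_2)=y\mathbf D$ is nonzero, and \eqref{eq:linear} gives $g_1P_0^*+g_2P_0\equiv0\pmod{x^L}$. After multiplication by $P_0$, this contradicts (T2). So $f\ne0$. Multiplying the two equations \eqref{eq:linear} by the adjugate of $\mathbf E$, we obtain
\[
fQ_0^*=f_{11}P_0^*+f_{12}P_0+x^Lr_1,\qquad fQ_0=f_{21}P_0^*+f_{22}P_0+x^Lr_2,
\]
with $\deg f,\deg f_{ij}\le2w$ and $\deg r_i\le3w$. Multiply these two equations together and use $Q_0Q_0^*=P_0P_0^*$. Property (T2) then yields the identity of quadratic forms
\[
(f_{11}X+f_{12}Y)(f_{21}X+f_{22}Y)=f^2XY.
\]
Hence $f_{21}=0$ or $f_{22}=0$, and accordingly
\[
A_0(fB_0^*-f_{22}B_0)=x^Lr_2\qquad\text{or}\qquad B_0^*(fA_0-f_{21}A_0^*)=x^Lr_2 .
\]
If $r_2\ne0$, then $A_0$ or $B_0^*$ divides $r_2$, and so has degree at most $3w$. If $r_2=0$, then $B_0^*/B_0=f_{22}/f$ or $A_0/A_0^*=f_{21}/f$. In every case $P_0$ is special. This contradiction proves the claim.

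Fix an element of $\cC$ with $\delta_1\ne0$. The equation $\delta\delta_1^\dagger=\delta^\dagger\delta_1$ is linear in $\delta$, so it holds whenever $x^L\delta$ is a difference of two elements of $\cC$. For $\delta\ne0$, comparing degrees gives $\deg\delta+\ord\delta=\deg\delta_1+\ord\delta_1$. Thus the smallest and largest exponents of every nonzero difference have the same average $m$. No such difference is supported in $\{j\in W:j<m\}$ or in $\{j\in W:j>m\}$. Lemma~\ref{lem:code}, with $T=2$, finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twin}]
Condition on the outer coefficients, and sum the bound of Proposition~\ref{prop:class} over the classes in Proposition~\ref{prop:few}. The probability that $P$ is typical and has a non-trivial twin is at most
\[
n^{k/(\log k)^3-ck/(\log k)^2}\le\exp\bigl(-k/(\log k)^3\bigr).
\]
With Proposition~\ref{prop:typical}, the total probability is $O(\exp(-N/\Lambda^3))$. By \eqref{eq:parameters} we have $N/\Lambda^3\ge k^{1/20}$, and in the binary case $N/\Lambda^3=k/(\log k)^{5D}$.
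\end{proof}

\section{Proof of Theorem~\ref{thm:main}, Theorem~\ref{thm:general} and Theorem~\ref{thm:noncyc}}

It remains to deal with reciprocal factors. When $n$ is very large in terms of $k$, we exploit the randomness in the positions of the marked indices.

\begin{lemma}\label{lem:switch}
Let $1\le s\le10$ and $\tau\ge0$, and let $\cE$ be a set of polynomials. Suppose that, for every possible value $F$ of $P$ and all nonzero integers $e_1,\dots,e_s\in[-2H,2H]$, at most $\tau n^s$ tuples $(j_1,\dots,j_s)\in\{1,\dots,n-1\}^s$ satisfy $F+\sum_ie_ix^{j_i}\in\cE$. Then
\[
\Prob(P\in\cE\text{ and at least }k/2\text{ indices are marked})\ll H^s\tau .
\]
\end{lemma}

\begin{proof}
Let $Y$ be the number of $s$-tuples of distinct marked indices. Replacing the coefficients at such a tuple by $b$, we see that
\[
\E[Y\mathbf 1_{P\in\cE}]\le\sum_{e_1,\dots,e_s\ne0}\ \prod_{i=1}^s\frac{\mu(b+e_i)}{\mu(b)}\ \E\,\#\Bigl\{(j_i):P+\sum_ie_ix^{j_i}\in\cE\Bigr\}\le\Bigl(\frac{pn}{\mu(b)}\Bigr)^s\tau .
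\]
Now use that $\mu(b)\ge1/(3H)$, and that $Y\gg k^s$ when at least $k/2$ indices are marked.
\end{proof}

By Chernoff's bound, the probability that fewer than $k/2$ indices are marked is at most $e^{-k/10}$.

\begin{proposition}\label{prop:reciprocal}
The probability that $P$ and $P^*$ have a common root that is not a root of unity is
\[
\ll\min\bigl\{\exp(-k^{1/7}),\ \exp(-k/(\log n)^6)\bigr\}.
\]
\end{proposition}

\begin{proof}
By Dobrowolski's theorem \cite{Dob79}, if $\alpha\ne0$ is algebraic of degree at most $2n$ and is not a root of unity, then its minimal polynomial $G\in\Z[x]$ satisfies
\begin{equation}\label{eq:dob}
\log\Mah(G)\gg(\log n)^{-3}.
\end{equation}

Suppose first that $k\le(\log n)^6$. We apply Lemma~\ref{lem:switch} with $s=1$. If $F+e_1x^j$ vanishes at both $\alpha$ and $1/\alpha$, then $F(\alpha)F(1/\alpha)=e_1^2$. So $\alpha$ is a root of $FF^*-e_1^2x^n$. This polynomial does not depend on $j$. It has degree $2n$, nonzero constant term and Mahler measure $n^{O(1)}$. By \eqref{eq:dob}, it has $O((\log n)^4)$ noncyclotomic irreducible factors, and each of them divides $F+e_1x^j$ for at most one $j$. The probability in question is therefore
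\[
\ll e^{-k/10}+H(\log n)^4/n\ll e^{-k/10}+n^{-1/2}\ll\exp(-k^{1/7}).
\]
The second bound is trivial in this range.

Now suppose that $k>(\log n)^6$. Here we adapt the proof of \cite[Proposition 3.2]{Kog26}, which builds on \cite{BV19}. Let $T=C(\log n)^4$ with $C$ large. For each prime $q\in(T,2T]$, put
\[
I_q=\{1\le j<n/2:\ 2j\equiv n\ (\mathrm{mod}\ q),\ a_j\ne a_{n-j}\}.
\]
The events $a_j\ne a_{n-j}$ are independent and have probability at least $p$. So, outside an event of probability $O(Te^{-ck/T})$, we have $|I_q|\ge k/(10T)$ for all $q$. Also $P+P^*\ne0$, outside an event of probability at most $(1-p)^{\lfloor(n-1)/2\rfloor}\le e^{-k/3}$. Condition on the unordered pairs $\{a_j,a_{n-j}\}$, which determine $P+P^*$ and the sets $I_q$, and assume that neither exceptional event occurs. The pairs with $j\ge1$ and distinct entries are still ordered independently and uniformly.

A common root of $P$ and $P^*$ is one of the at most $n$ nonzero roots of $P+P^*$. Fix such a root $\alpha$ that is not a root of unity. As observed in \cite{Dob79}, at most $\log_2n$ primes $q$ satisfy $\Q(\alpha^q)\ne\Q(\alpha)$, because for distinct such primes $q_1,q_2,\dots$ the fields $\Q(\alpha^{q_1\cdots q_i})$ strictly decrease. So we may choose $q\in(T,2T]$ with $\Q(\alpha^q)=\Q(\alpha)$. If $G$ is the minimal polynomial of $\alpha$, then that of $\alpha^q$ has Mahler measure $\Mah(G)^q$, which exceeds $2Hn$ by \eqref{eq:dob}. Hence $\alpha$ is not a root of any nonzero $\delta\in\Z[x]$ that has $\|\delta\|_1\le2Hn$ and is supported in one residue class modulo $q$.

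The indices $j$ and $n-j$, for $j\in I_q$, all lie in one such class. So, given the order of the other pairs, at most one ordering of the pairs in $I_q$ gives $P(\alpha)=0$. Altogether the probability is
\[
\ll Te^{-ck/T}+e^{-k/3}+n2^{-k/(10T)}\ll\exp(-k/(\log n)^5).
\]
This implies both bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noncyc}]
By Proposition~\ref{prop:typical}, Theorem~\ref{thm:twin} and Proposition~\ref{prop:reciprocal}, we may assume that $P$ is typical, that it has no non-trivial twin, and that all common roots of $P$ and $P^*$ are roots of unity. Let $\Phi$ be the product of the cyclotomic factors of $P$, with multiplicity, and let $I=P/\Phi$. By (T3), $I$ is nonconstant.

If $I$ were reducible over $\Q$, we could write $P=AB$ in $\Z[x]$, where each of $A$ and $B$ has a root that is not a root of unity. These roots are not roots of $P^*=A^*B^*$, so $A^*\ne\pm A$ and $B^*\ne\pm B$. Then $AB^*$ is a non-trivial twin, a contradiction.
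\end{proof}

We turn to cyclotomic factors. The Kolmogorov--Rogozin inequality \cite{Rog61} states that
\begin{equation}\label{eq:KR}
\max_{a\in\Z}\Prob(a_1+\dots+a_r=a)\ll(rp)^{-1/2}.
\end{equation}
For roots of unity of large order we use the structure of vanishing sums, as Kalogirou \cite{Kal24} does for a fixed number of terms.

\begin{lemma}\label{lem:cyclotomic}
The probability that $P$ vanishes at a root of unity other than $\pm1$ is $O(k^{-1})$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a primitive $m$th root of unity, with $m\ge3$ and $\varphi(m)\le n$. The event $P(\zeta)=0$ depends only on $m$.

Suppose that $m\le\sqrt k$. For $0\le i<m$, let $S_i$ be the sum of the $a_j$ with $j\equiv i\pmod m$. These sums are independent, and the equation $P(\zeta)=0$ determines $S_0,\dots,S_{\varphi(m)-1}$ from the others. By \eqref{eq:KR},
\[
\Prob(P(\zeta)=0)\le(Cm/k)^{\varphi(m)/2}.
\]
The finitely many $m$ with $2\le\varphi(m)<6$ contribute $O(k^{-1})$. Each of the others contributes $O(k^{-3/2})$, and there are at most $\sqrt k$ of them.

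Suppose that $m>\sqrt k$. Mann's theorem \cite{Man65} concerns a vanishing linear combination of $r$ roots of unity, with nonzero rational coefficients and no vanishing proper subsum. It states that the ratio of any two of these roots has order dividing the product of the primes up to $r$. We deduce that, for nonzero integers $e_i$ and any $z\in\CC$, the equation
\[
e_1\xi_1+\dots+e_{10}\xi_{10}=z
\]
has $O(m^5)$ solutions in $m$th roots of unity. Indeed, subtract one fixed solution, and split the resulting $20$ terms into minimal vanishing subsums. There are $O(1)$ possible splittings. A subsum containing a term of the fixed solution leaves $O(1)$ choices for its unknowns. Every other subsum contains at least two unknowns and leaves $O(m)$ choices.

Each $m$th root of unity equals $\zeta^j$ for at most $n/m+1\le2n/\varphi(m)$ indices $j$. So Lemma~\ref{lem:switch} applies to the event $P(\zeta)=0$, with $s=10$ and $\tau\ll m^5\varphi(m)^{-10}\ll m^{-4}$. The total contribution of all $m>\sqrt k$ is therefore
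\[
\ll e^{-k/10}+H^{10}k^{-3/2}\ll k^{-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
If $P(1)P(-1)=0$, then $P$ is reducible. Conversely, Theorem~\ref{thm:noncyc} and Lemma~\ref{lem:cyclotomic} give
\begin{equation}\label{eq:other}
\Prob\bigl(P\text{ is reducible over }\Q\text{ and }P(1)P(-1)\ne0\bigr)\ll k^{-1}.
\end{equation}
Finally, $\Prob(P(1)P(-1)=0)\ll k^{-1/2}$, by \eqref{eq:KR} applied to the sum of the coefficients of even index.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $P=P_{n,\beta}$, so that $V\le k\le2V$. Since $P(1)>0$, Theorem~\ref{thm:general} reduces \eqref{eq:main} to an estimate for $\Prob(P(-1)=0)$. Put
\[
m=\lfloor(n-1)/2\rfloor,\qquad\kappa=\beta(1-\beta),\qquad S=\sum_{i=1}^m(a_{2i}-a_{2i-1}).
\]
Then $P(-1)=S$ for odd $n$, and $P(-1)=S+2-a_{n-1}$ for even $n$, where $a_{n-1}$ is independent of $S$. For $|\theta|\le\pi$, the characteristic function of $S$ is
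\[
\bigl(1-4\kappa\sin^2(\theta/2)\bigr)^m=e^{-m\kappa\theta^2}+O\bigl(V\theta^4e^{-cV\theta^2}\bigr).
\]
Fourier inversion gives, for $|j|\le2$,
\[
\Prob(S=j)=\frac1{\sqrt{4\pi m\kappa}}+O(V^{-3/2})=\frac1{\sqrt{2\pi V}}+O(V^{-3/2}).
\]
This proves \eqref{eq:main}.

For the second assertion take $\beta=r/(n-1)$, so that $k\asymp\min(r,n-1-r)$. By Stirling's formula, $\Prob(P(1)=r+2)\gg k^{-1/2}$. Conditionally on this event, $P$ is uniformly distributed on the polynomials in question. The two conditions $P(1)=r+2$ and $P(-1)=0$ determine both the sum of the coefficients of even index and the sum of those of odd index. By \eqref{eq:KR}, they hold together with probability $O(k^{-1})$. With \eqref{eq:other}, this gives
\[
\Prob\bigl(P\text{ is reducible over }\Q\text{ and }P(1)=r+2\bigr)\ll k^{-1}.
\]
Dividing by $\Prob(P(1)=r+2)$ completes the proof.
\end{proof}

\end{document}
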